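\documentclass[11pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\usepackage[a4paper]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\He}{\mathbb{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ad}{Ad}

\title[Flows of horizontal vector fields]{Uniqueness thresholds for flows of horizontal vector fields in Carnot groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

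\begin{abstract}
We show that the DiPerna--Lions theorem fails for horizontal vector fields with horizontal regularity, in every noncommutative Carnot group. If the step is $s$, there is a divergence-free horizontal field, smooth in time and of class $C^{s-1,\alpha}_\rH$ for all $\alpha<1$, that has uncountably many incompressible flows and whose continuity equation is ill-posed. This regularity is optimal.
For autonomous fields in Heisenberg groups we find a different threshold. Uniqueness fails in $C^{1,\alpha}_\rH$ for $\alpha<\frac12$ and holds for $\alpha>\frac12$, although such fields need not have Euclidean bounded variation. The autonomous counterexample lifts to all noncommutative Carnot groups.
Our constructions start from the device by which Magnani and Mirmina, after Kirchheim and Serra Cassano, produce intrinsic regular surfaces of large Euclidean dimension.
\end{abstract}

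\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A vector field $b$ with one weak derivative may have several integral curves through a given point. DiPerna and Lions discovered that uniqueness is restored when the curves are considered all together, through the continuity equation
\begin{equation}\label{eq:CE}
\partial_t\rho+\dv(\rho\, b)=0,\qquad \rho(0,\cdot)=\rho_0 .
\end{equation}

\begin{theorem}[DiPerna and Lions \cite{DL}, Ambrosio \cite{Amb}]\label{T.DL}
Let $b\in L^1(0,T;BV_{\rm loc}(\R^q,\R^q))$ be bounded and have bounded divergence. Then $b$ has a unique regular Lagrangian flow, and \eqref{eq:CE} has a unique bounded solution for each bounded $\rho_0$.
\end{theorem}

In a Carnot group the admissible velocities are horizontal, and regularity is measured by horizontal derivatives. The corresponding problem is therefore the following. \emph{Does Theorem~\ref{T.DL} hold for horizontal vector fields whose coefficients have horizontal Sobolev, or even horizontal Lipschitz, regularity?}

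To our knowledge, this has remained open even in the first Heisenberg group $\He^1$. The theory of Ambrosio and Trevisan in metric measure spaces, \cite{AT}, requires a bound on the deformation of $b$, rather than on its horizontal derivatives. Magnani and Trevisan, \cite{MT}, proved uniqueness for Lipschitz horizontal fields at equilibrium points and under an involutivity condition. They also showed that an individual Cauchy problem may have several solutions, a phenomenon that is compatible with the conclusion of Theorem~\ref{T.DL}. Recently, well-posedness under horizontal Sobolev regularity has been obtained for \emph{contact} vector fields, by Ambrosio, Somma, Verzellesi and Vittone in $\He^n$, \cite{ASVV}, and by the last three authors in Carnot groups, \cite{SVV}. A nonzero horizontal field of $\He^n$ is never contact.

Our first result answers the question in the negative. The spaces $C^{h,\alpha}_\rH$ and the notion of flow are recalled in Section~\ref{sec:prel}.

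\begin{theorem}\label{T.time}
Let $\G$ be a Carnot group of step $s\ge2$. There is a divergence-free horizontal field $b$, belonging to $C^\infty([0,2];C^{s-1,\alpha}_\rH(\G))$ for every $0<\alpha<1$, such that
\begin{enumerate}[label=\upshape(\roman*)]
\item almost every point of $\G$ is the initial point of uncountably many integral curves;
\item $b$ has uncountably many incompressible regular Lagrangian flows;
\item \eqref{eq:CE} has two distinct nonnegative bounded solutions for some $\rho_0\in C^\infty_c(\G)$.
\end{enumerate}
\end{theorem}

The regularity cannot be raised. Horizontal derivatives of order at most $s$ control all Euclidean first derivatives, so fields of class $C^{s-1,1}_\rH$ are covered by the Cauchy--Lipschitz theorem. Thus, on the scale $C^{h,\alpha}_\rH$, uniqueness holds exactly when it follows from the Euclidean theory.

One might expect the same threshold for autonomous fields. In Heisenberg groups it is lower by half a horizontal derivative.

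\begin{theorem}\label{T.aut}
Every noncommutative Carnot group carries an autonomous divergence-free horizontal field, of class $C^{1,\alpha}_\rH$ for every $0<\alpha<\frac12$, with the following property. On each time interval $[0,T]$, conclusions {\upshape(ii)} and {\upshape(iii)} of Theorem~\ref{T.time} hold, and {\upshape(i)} holds for almost every point of a nonempty open set.
\end{theorem}

\begin{theorem}\label{T.pos}
Let $b\in C^{1,\alpha}_\rH(\He^n)$ be an autonomous horizontal field, with $\alpha>\frac12$. On each time interval $[0,T]$, $b$ has a unique regular Lagrangian flow, and \eqref{eq:CE} has a unique bounded solution for each bounded $\rho_0$.
\end{theorem}

The fields in Theorem~\ref{T.pos} are in general only $\frac{1+\alpha}2$-H\"older continuous in the vertical variable, so Theorem~\ref{T.DL} does not apply to them.

The counterexamples rest on an idea of Magnani and Mirmina, \cite{MM}, that extends the work of Kirchheim and Serra Cassano, \cite{KSC}. If $u$ is a coordinate of degree two, the theorems of Alberti and Balogh, \cite{Alb,Bal}, provide a function $g$ of the horizontal variables such that $u-g$ has zero horizontal gradient on most of a cube. There, a $\frac{1+\alpha}2$-H\"older function of $u-g$ has essentially $1+\alpha$ horizontal derivatives. We use this device one scale at a time, to build velocities instead of surfaces. On most of each small cell, a corrected vertical coordinate is almost constant in the horizontal directions. A velocity depending on it can be small in $C^{1,\alpha}_\rH$, and yet turn a vertical separation of two particles into a much larger horizontal one. A horizontal drift then recreates a vertical separation, since the group is noncommutative.

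We repeat this cycle infinitely many times and reflect the field, as in the Euclidean examples of Aizenman and Depauw, \cite{Aiz,Dep}. An invariant cone argument, of the kind familiar in hyperbolic dynamics, shows that the limit of the flow maps has nonatomic fibres.

In the autonomous case, a particle cannot wait inside a cell. It crosses many of them, and their effects cancel. For Theorem~\ref{T.aut} we use Rudin--Shapiro polynomials to keep the total effect of $M$ cells of order $\sqrt M$. For Theorem~\ref{T.pos} we prove, by an induction on time scales and a large sieve inequality in the spirit of \cite{Gal}, that essentially this much cancellation always occurs. Deducing uniqueness from the regularity of a field averaged along a curve is an idea from \cite{Dav,CG}. The critical vertical exponent $\frac34$ also appears in the theorem of Champagnat and Jabin on Newton's equation with $H^{3/4}$ forces, \cite{CJ}. For a threshold concerning random Euclidean fields, see \cite{CHR}.

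We do not settle the endpoint $\alpha=\frac12$. The autonomous threshold in a general Carnot group also remains to be found. It does not depend on the step alone, see Remark~\ref{rem:product}.

\section{Preliminaries}\label{sec:prel}

Let $\G$ be a Carnot group with stratified Lie algebra $V_1\oplus\dots\oplus V_s$. We fix a basis $X_1,\dots,X_q$ of left-invariant vector fields adapted to the stratification, where $X_1,\dots,X_m$ span $V_1$. We write $\delta_r$ for the dilations and $d$ for the Carnot--Carath\'eodory distance. The Haar measure $\LL$ is the Lebesgue measure in exponential coordinates, and $|A|=\LL(A)$. The flow of a left-invariant field consists of right translations, which preserve $\LL$. The letters $C,c$ denote positive constants that may change from line to line and never depend on the scale index $k$.

\begin{defn}
For an integer $h\ge1$ and $0<\alpha\le1$, the Banach space $C^{h,\alpha}_\rH(\G)$ consists of the functions whose horizontal derivatives of order $0,\dots,h$ are bounded and continuous, those of order $h$ being $\alpha$-H\"older continuous with respect to $d$. A horizontal field $b=\sum_{i\le m}b^iX_i$ is identified with its vector of coefficients. Its divergence is $\sum_{i\le m}X_ib^i$.
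\end{defn}

A function with bounded horizontal gradient is Lipschitz for $d$. Hence
\begin{equation}\label{eq:interp}
|f|\le Aw,\quad |\nabla_\rH f|\le A\quad\Longrightarrow\quad |f(p)-f(p')|\le 2Aw^{1-\alpha}d(p,p')^\alpha .
\end{equation}

\begin{defn}
A \emph{regular Lagrangian flow} of $b$ is a Borel map $F\colon[0,T]\times\G\to\G$ such that $F(\cdot,p)$ is an integral curve starting at $p$ for a.e.\ $p$, and $F(t,\cdot)_\#\LL\le C\LL$ for all $t$. It is \emph{incompressible} if $F(t,\cdot)_\#\LL=\LL$ for all $t$. Flows that agree for a.e.\ $p$ are identified.
\end{defn}

\begin{remark}\label{rem:iii}
If $F$ is a regular Lagrangian flow and $\rho_0$ is bounded, the density of $F(t,\cdot)_\#(\rho_0\LL)$ is a bounded, weakly continuous solution of \eqref{eq:CE}. Suppose that two flows are, at time $T$, different measure-preserving bijections modulo null sets. Since countably many nonnegative functions in $C^\infty_c$ separate points, one of them gives rise to two different solutions.
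\end{remark}

In the opposite direction we have the following result, \cite[Theorem~8.2.1]{AGS}, where $\mathrm{ev}_t(\gamma)=\gamma(t)$.

\begin{theorem}[Superposition principle]\label{T.sup}
Let $b$ be a bounded Borel field on $\R^q$, and let $(\mu_t)$ be a narrowly continuous family of finite nonnegative measures solving the continuity equation. Then $\mu_t=(\mathrm{ev}_t)_\#\eta$ for a finite measure $\eta$ on the integral curves of $b$.
\end{theorem}

We represent $\He^n$ as $\R^{2n}\times\R$, with the product
\[
(z,u)(\tilde z,\tilde u)=\big(z+\tilde z,\,u+\tilde u+\tfrac12\omega(z,\tilde z)\big),
\]
where $\omega$ is the standard symplectic form.

Three classical facts of Fourier analysis will be needed. \emph{Bernstein's inequality} states that $\|f'\|_\infty\le\tau\|f\|_\infty$ for a bounded function on $\R$ with spectrum in $[-\tau,\tau]$. The \emph{Rademacher--Menshov inequality} states that, for $k\ge1$,
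\begin{equation}\label{eq:RM}
\int_0^{2\pi}\max_{J\le 2^k}\Big|\sum_{0\le j<J}a_je^{ij\theta}\Big|^2d\theta\le Ck^2\sum_{0\le j<2^k}|a_j|^2,
\end{equation}
see \cite{Zyg}. Finally, for $M=2^k$, the \emph{Rudin--Shapiro polynomials} $R_k,\tilde R_k$ have degree $M-1$ and coefficients $\pm1$. On the unit circle they satisfy $|R_k|^2+|\tilde R_k|^2=2M$, and all their partial sums are bounded by $C\sqrt M$, see \cite{Rud}.

\section{Horizontal vector fields with many flows}\label{sec:time}

In this section we prove Theorem~\ref{T.time}. Both of our counterexamples use the next two lemmas, whose proofs are postponed to Section~\ref{sec:fibres}.

\begin{lemma}\label{lem:cone}
Let $e\in\R^q$ be a unit vector and let $1\le N_1\le N_2\le\cdots$. Let $\Psi_k$ be measure-preserving diffeomorphisms of $\R^q$ such that $\pi_k=\Psi_k^{-1}\circ\dots\circ\Psi_1^{-1}$ converges locally uniformly to a map $\pi$, and let $Z_k$ be Borel sets. Assume that for each ball $B$ we have $\sum_k|Z_k\cap B|<\infty$, and that there is $C=C(B)\ge2$ with the following property. For $k\ge C$ and $p\in B\setminus Z_k$, some linear form $\ell$ satisfies
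\begin{gather}
|\Psi_k(p+v)-\Psi_k(p)-\ell(v)e|\le C|v|\qquad\text{if }|v|\le C^{-k},\label{eq:H1}\\
|\ell|\le CN_k|\ell(e)|,\qquad k^3N_k\le C|\ell(e)|.\label{eq:H2}
\end{gather}
Then $\pi$ is not injective on any measurable set of positive measure.
\end{lemma}

\begin{lemma}\label{lem:rok}
Let $\pi\colon\R^q\to\R^q$ be a Borel map with $\pi_\#\LL=\LL$ that is not injective on any measurable set of positive measure. Then there is $\Upsilon\colon\R^q\to\R/\Z$ such that $(\pi,\Upsilon)$ is a measure-preserving bijection onto $\R^q\times\R/\Z$, modulo null sets. In particular, almost every fibre of $\pi$ is uncountable.
\end{lemma}

Let $s\ge2$. There are $X\in V_1$ and $g\in\G$ such that $\Ad_{g^{-1}}X$ has a nonzero component in $V_s$. Otherwise, differentiating $s-1$ times in $g$, all brackets of $s$ horizontal vectors would vanish. We choose the basis so that $X=X_1$ and the $X_q$-component $c_0$ of $\Ad_{g^{-1}}X_1$ is not zero.

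Throughout this section we identify $\G$ with $\R^q$ by
\[
p=\exp(x_2X_2+\dots+x_qX_q)\exp(x_1X_1).
\]
Then $X_1=\partial_1$, $X_q=\partial_q$, and $\LL$ is still the Lebesgue measure. The $j$-th coordinate of $a^{-1}p$ is $p_j-a_j$ plus a polynomial in coordinates of lower degree. Solving for $a_1,\dots,a_q$ in turn, we see that the sets $a\cdot[0,1)^q$, $a\in\Z^q$, form a partition of $\G$.

For $k\ge3$ and $i=1,2,3$, put $Q_k^i=(ik^{-2},1-ik^{-2})^q$. The next lemma cuts off the shear $x_qX_1$, keeping it horizontal and divergence-free. The correction is of the type used in Rumin's complex, \cite{Rum}.

\begin{lemma}\label{lem:cell}
There is a smooth divergence-free horizontal field $W_k$, compactly supported in $(0,1)^q$, that equals $x_qX_1$ on $Q_k^1$. Each derivative of its coefficients is bounded by a constant times a power of $k$.
\end{lemma}

\begin{proof}
Since $X_q$ is a sum of brackets of horizontal fields, $X_q=\sum_{i\le m}X_iD_i$ for some left-invariant differential operators $D_i$. Take $\chi\in C_c^\infty((0,1)^q)$ equal to $1$ on $Q^1_k$, with derivatives of order $j$ bounded by $C_jk^{2j}$. We set $\psi=\chi x_q^2/2$ and
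\[
W_k=(X_q\psi)X_1-\sum_{i\le m}(D_iX_1\psi)X_i .
\]
Its divergence is $X_1X_q\psi-X_qX_1\psi=0$. On $Q_k^1$ we have $X_1\psi=0$ and $X_q\psi=x_q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.time}]
\emph{Step 1. The field.} We set
\[
w=2^{-k},\qquad r_k=e^{-\sqrt k},\qquad g_k=\delta_{r_k}g,\qquad N_k=r_k^{1-s},\qquad A_k=k^3N_k^2 .
\]
For $a\in\delta_w\Z^q$, we define $B_k$ on the cell $a\cdot\delta_w[0,1)^q$ as the horizontal field with coefficients $A_kw^sW_k(\delta_{1/w}(a^{-1}p))$. This gives a smooth divergence-free field on $\G$. Its horizontal derivatives of order $j\le s$ are bounded by $Ck^CA_kw^{s-j}$. By \eqref{eq:interp},
\begin{equation}\label{eq:Bk}
\|B_k\|_{C^{s-1,\alpha}_\rH}\le Ck^CA_k2^{-(1-\alpha)k}.
\end{equation}
Let $T_k$ be the time-one map of $B_k$. We put $\Psi_k(p)=T_k(pg_k)$ for $k\ge3$, and $\Psi_1=\Psi_2=\mathrm{id}$.

Write $g^{-1}=\exp(Y_1)\cdots\exp(Y_L)$ with $Y_i\in V_1$. For $k\ge3$ we split $[1-\frac1k,1-\frac1{k+1}]$ into $L+1$ equal intervals. On these we let $b$ be successively
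\[
-B_k,\quad r_kY_1,\quad\dots,\quad r_kY_L,
\]
each multiplied by a rescaled copy of a fixed bump function of $t$, with integral one. The flow across the $k$-th interval is $\Psi_k^{-1}$. We set $b=0$ at the remaining times of $[0,1]$, and $b(t)=-b(2-t)$ on $[1,2]$. Each time derivative costs a factor $Ck^2$, whereas $r_k$ and \eqref{eq:Bk} decay faster than every power of $k$. Hence $b$ has the stated regularity.

Let $F(t,\cdot)$, $t<1$, be the classical flow. Since $d(F(t,p),F(t',p))\le C|t-t'|$, it converges uniformly as $t\to1$ to a continuous map $\pi=F(1,\cdot)$ at bounded distance from the identity. Thus $\pi_\#\LL=\LL$.

\emph{Step 2. The hypotheses of Lemma~\ref{lem:cone}.} We take $e=e_1$. Let $Z_k$ be the set of $p$ such that $pg_k$ lies in none of the sets $a\cdot\delta_wQ_k^3$. For a ball $B$ we have $|Z_k\cap B|\le Ck^{-2}$.

Let $k$ be large, $p\in B$ and $pg_k\in a\cdot\delta_wQ_k^3$. The corrected vertical coordinate $P_a(p')=x_q(a^{-1}p')$ satisfies $X_1P_a=0$, and $B_k=A_kP_aX_1$ on $a\cdot\delta_wQ_k^1$. Since $A_kw^{s-1}<k^{-2}$, a trajectory starting in $a\cdot\delta_wQ_k^2$ remains in that region up to time one. Therefore
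\[
\Psi_k(p')=p'g_k+A_kP_a(p'g_k)\,e_1\qquad\text{for }|p'-p|\le cw^sk^{-2}.
\]
The maps $p'\mapsto p'g_k$ and $P_a$ are polynomials with bounded coefficients. If $\ell$ is the differential at $p$ of $A_kP_a(\cdot\, g_k)$, then \eqref{eq:H1} holds and $|\ell|\le CA_k$.

The right translation by $g_k$ sends $X_1$ to the left-invariant field $\Ad_{g_k^{-1}}X_1$, whose $X_q$-component is $c_0r_k^{s-1}$. All coordinates of $a^{-1}pg_k$ are $O(w)$, hence
\[
\ell(e_1)=A_k\big((\Ad_{g_k^{-1}}X_1)\,x_q\big)(a^{-1}pg_k)=A_k\big(c_0/N_k+O(w)\big).
\]
As $wN_k\to0$, we obtain \eqref{eq:H2}.

\emph{Step 3. The flows.} Lemmas~\ref{lem:cone} and~\ref{lem:rok} now apply to $\pi$. For $\theta\in\R/\Z$, let $\sigma_\theta$ be the measure-preserving bijection that fixes $\pi$ and adds $\theta$ to $\Upsilon$. Then
\[
F_\theta(t,p)=\begin{cases}F(t,p)&0\le t\le1,\\ F(2-t,\sigma_\theta p)&1<t\le2,\end{cases}
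\]
is an incompressible regular Lagrangian flow, and $F_\theta(2,\cdot)=\sigma_\theta$. This proves (ii), and (iii) follows from Remark~\ref{rem:iii}. Replacing $\sigma_\theta p$ by any point of the fibre of $\pi$ through $p$, we get (i).
\end{proof}

\begin{remark}\label{rem:product}
Extend $b$ by zero outside $[0,2]$. Then $\partial_t+b$ is an autonomous divergence-free horizontal field on the Carnot group $\R\times\G$. It is of class $C^{s-1,\alpha}_\rH$ for all $\alpha<1$, and its continuity equation is ill-posed. In particular, Theorem~\ref{T.pos} fails in $\R\times\He^1$ for every $\alpha<1$.
\end{remark}

\section{The case of autonomous vector fields}\label{sec:aut}

We first work in $\He^n$. Write $z=(x,y,z')\in\R\times\R\times\R^{2n-2}$, with $x,y$ conjugate variables. In this section only, we replace the vertical coordinate $u$ by $xy/2-u$, keeping its name. The horizontal frame becomes
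\[
X=\partial_x+y\partial_u,\qquad Y=\partial_y,\qquad X_i'=\partial_{z_i'}+a_i(z')\partial_u,
\]
where each $a_i$ is linear. We regard $x$ as a clock. Then $X$ describes the free motion of a particle with position $u$ and velocity $y$, which we shall perturb by many small kicks.

For large $k$ we set
\[
M=2^k,\qquad w=k^{-24}M^{-1},\qquad \kappa=k^{-9}M^{-3/2}=k^{27}w^{3/2}.
\]
We divide $\R^{2n-2}$ into cubes of side $w$. On the cube with centre $\bar z'$ we put $g(z')=\sum_ia_i(\bar z')z_i'$, so that
\begin{equation}\label{eq:primitive}
X_i'(u-g)=a_i(z'-\bar z')=O(w).
\end{equation}
Let $\chi_k\colon\R^{2n-2}\to[0,1]$ be smooth, vanish near the faces of the cubes, and equal $1$ outside a fraction $Ck^{-2}$ of each cube. We take its derivatives of order $i\le2$ bounded by $C(k^2/w)^i$. If $n=1$, then $g=0$ and $\chi_k=1$.

\begin{lemma}\label{lem:kick}
Fix a smooth periodic function $f\colon\R\to\R$. For large $k$ and any $\bar x\in\R$ there is a smooth divergence-free field $b$, spanned by $X$ and $Y$, with the following properties.
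\begin{enumerate}[label=\upshape(\roman*)]
\item $b-X$ is supported in $\{|x-\bar x|<w/2\}$, and its horizontal derivatives of order $i=0,1,2$ are bounded by $C\kappa(k^2/w)^i$.
\item Outside this slab, the trajectories of $b$ are obtained by following $X$ and applying at $x=\bar x$ the jump $y\mapsto y+w\kappa\chi_kf\big((u-g)/w^2\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mu\in C_c^\infty(-\frac12,\frac12)$ be even, with integral one. Then $\mu_1(\xi)=\int_{-\infty}^\xi\xi'\mu(\xi')\,d\xi'$ also belongs to $C_c^\infty(-\frac12,\frac12)$. Over each cube we set
\[
\xi=\frac{x-\bar x}w,\qquad \varphi=\frac{u-(x-\bar x)y-g(z')}{w^2}.
\]
Since $\kappa$ is small, the equation $\varphi=\varphi_0-\kappa\chi_kf(\varphi_0)\mu_1(\xi)$ defines $\varphi_0$ as a smooth function of $(\xi,\varphi,\kappa\chi_k)$. We put
\[
b=\frac{\partial\varphi_0}{\partial\varphi}\,\big(X+\kappa\chi_kf(\varphi_0)\mu(\xi)\,Y\big).
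\]
The coordinates $(x,y,z',\varphi)$ have constant Jacobian, and in them $X=\partial_x$ and $Y=\partial_y-(\xi/w)\partial_\varphi$. Implicit differentiation gives
\[
b=(\partial_\varphi\varphi_0)\,\partial_x-(\partial_x\varphi_0)\,\partial_\varphi+(\partial_\varphi\varphi_0)\,\kappa\chi_kf(\varphi_0)\mu(\xi)\,\partial_y .
\]
No coefficient depends on $y$, so $\dv b=0$. Moreover, $\varphi_0$ is constant along trajectories. Hence $\varphi$ has the same value $\varphi_0$ on the two sides of the slab, while $y$ increases by $w\kappa\chi_kf(\varphi_0)$. This is (ii).

The coefficients of $b-X$ are $\kappa\chi_k$ times smooth functions of $(\xi,\varphi,\kappa\chi_k)$ with bounded derivatives. By \eqref{eq:primitive}, the horizontal derivatives of $\xi$ and $\varphi$ of order $i=1,2$ are $O(w^{-i})$ in the slab. This gives (i).
\end{proof}

We now choose the profiles of the kicks. Define $\eps_j,\tilde\eps_j\in\{0,\pm1\}$ by $\sum\eps_j\zeta^j=R_k(\zeta^2)$ and $\sum\tilde\eps_j\zeta^j=\tilde R_k(\zeta)$, and let
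\[
f_j(U)=\eps_j\sin U+\tfrac12\tilde\eps_j\sin2U,\qquad 0\le j<2M.
\]
There is $D=C\sqrt M$ such that
\begin{equation}\label{eq:partial}
\Big|\sum_{j<J}f_j^{(r)}(U+jP)\Big|\le D\qquad\text{for }J\le2M,\quad r=0,1,2,\quad U,P\in\R.
\end{equation}
The complete sum
\[
S(U,P)=\sum_{j<2M}f_j'(U+jP)=\operatorname{Re}\big(e^{iU}R_k(e^{2iP})+e^{2iU}\tilde R_k(e^{2iP})\big)
\]
has mean square $M$ in the variable $U$. The function $e^{2iU}S$ is a product of at most four factors that are affine in $e^{iU}$. Where $|S|<k^{-8}\sqrt M$, one of these is smaller than $k^{-2}$ times its maximum modulus. Therefore
\begin{equation}\label{eq:sublevel}
\big|\{U\in[0,2\pi]:|S(U,P)|<k^{-8}\sqrt M\}\big|\le Ck^{-2}\qquad\text{for every }P.
\end{equation}

\begin{lemma}\label{lem:block}
Consider the recursion
\begin{equation}\label{eq:rec}
P_{j+1}=P_j+\kappa f_j(U_j),\qquad U_{j+1}=U_j+P_{j+1},
\end{equation}
and let $(\dot U_j,\dot P_j)$ solve its linearization. For large $k$ we have
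\begin{gather*}
\max_{j\le 2M}|\dot P_j|\le C\big(|\dot P_0|+\kappa\sqrt M|\dot U_0|\big),\\
|\dot P_{2M}-\kappa S(U_0,P_0)\dot U_0|\le C\big(|\dot P_0|+k^{-9}\kappa\sqrt M|\dot U_0|\big).
\end{gather*}
The second derivatives of $(U_0,P_0)\mapsto(U_{2M},P_{2M})$ are bounded by $CM^5$.
\end{lemma}

\begin{proof}
Put $\nu=2M\kappa D=Ck^{-9}$ and $d_j=U_j-U_0-jP_0$, so that $d_i-d_{i-1}=P_i-P_0$. For $r=0,1$,
\[
\sum_{j<J}\big(f_j^{(r)}(U_j)-f_j^{(r)}(U_0+jP_0)\big)=\sum_{0<i<J}\int_{d_{i-1}}^{d_i}\sum_{i\le j<J}f_j^{(r+1)}(U_0+a+jP_0)\,da .
\]
By \eqref{eq:partial}, this has modulus at most $2D\sum_{i<J}|P_i-P_0|$. The case $r=0$ and induction on $J$ give $|P_J-P_0|\le2\kappa D$, as soon as $\nu\le\frac14$. The case $r=1$ then shows that $G_J=\sum_{j<J}f_j'(U_j)$ satisfies
\[
|G_J|\le2D,\qquad |G_{2M}-S(U_0,P_0)|\le4\nu D.
\]
Summing the linearized recursion, we get
\[
\dot P_J=\dot P_0+\kappa G_J\dot U_0+\kappa\sum_{0<i<J}(G_J-G_i)\dot P_i .
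\]
The last term is at most $4\nu\max_i|\dot P_i|$, and both estimates follow.

In particular, the composition of the first $J$ steps has derivative of norm at most $CM$. Its determinant is one, so the same holds for its inverse. Any composition of consecutive steps therefore has derivative at most $CM^2$. The chain rule expresses a second derivative as a sum of $2M$ terms, each bounded by $CM^2\cdot M^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.aut}]
\emph{Step 1. The field in $\He^n$.} Fix a large $k_1$, and define $x_k\downarrow0$ by $x_{k-1}-x_k=k^{-2}+2Mw$ for $k\ge k_1$. In the region $x_k<x<x_{k-1}$ we insert the fields of Lemma~\ref{lem:kick} with $f=f_j$ and $\bar x=x_k+k^{-2}+jw$, for $0\le j<2M$. The slabs are disjoint, and only finitely many different profiles occur. Elsewhere in $\{x\ge0\}$ we set $b=X$.

The map $\iota(x,y,z',u)=(-x,-y,z',u)$ is an isometric automorphism that reverses $X$ and $Y$. We extend the coefficients of $b$ to $\{x<0\}$ by $b\circ\iota=b$. If $\gamma$ is an integral curve, then so is $t\mapsto\iota\gamma(-t)$.

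By \eqref{eq:interp}, the contribution of the $k$-th region to $b-X$ has $C^{1,\alpha}_\rH$ norm at most
\[
C\kappa k^4w^{-1-\alpha}=Ck^{31}w^{\frac12-\alpha}.
\]
This is summable for $\alpha<\frac12$. Hence $b\in C^{1,\alpha}_\rH$ and $\dv b=0$. The coefficient of $X$ lies in $[\frac12,2]$ if $k_1$ is large.

\emph{Step 2. The limit map.} We identify each hyperplane $\{x=\mathrm{const}\}$ with $\R^{2n}$. Let $\Psi_k$ be the map from $\{x=x_k\}$ to $\{x=x_{k-1}\}$ given by the trajectories, with $\Psi_k=\mathrm{id}$ for $k<k_1$. It is a composition of shears, so it preserves measure. As in Section~\ref{sec:time}, the maps $\pi_k$ converge locally uniformly to a map $\pi$ with $\pi_\#\LL=\LL$.

All these maps fix $z'$. By the Borel--Cantelli lemma, almost every $z'$ satisfies $\chi_k(z')=1$ for all large $k$. For such a $z'$ we check the hypotheses of Lemma~\ref{lem:cone} in the plane $(y,u)$, with $e=\partial_y$ and $N_k=k^2$. The map $\Psi_k$ is given by \eqref{eq:rec}, with
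\[
P_0=\frac yw,\qquad U_0=\frac{u+k^{-2}y-g(z')}{w^2},\qquad \Psi_k(y,u)=\big(wP_{2M},\,w^2U_{2M}+g(z')\big).
\]
Let $Z_k=\{|S(U_0,P_0)|<k^{-8}\sqrt M\}$. By \eqref{eq:sublevel}, $|Z_k\cap B|\le Ck^{-2}$ for each ball $B$.

Let $\ell$ be the differential of the first component of $\Psi_k$. We have $\dot U_{2M}=\dot U_0+\sum_{j=1}^{2M}\dot P_j$, while $Mw\le1$ and $\kappa M^{3/2}\le1$. Thus Lemma~\ref{lem:block} shows that the differential of the second component is bounded by $C$. The second derivatives of $\Psi_k$ are at most $C^k$, and \eqref{eq:H1} follows. Since $\kappa\sqrt M/w=k^{15}$, the same lemma yields
\[
\Big|\ell(\dot y,\dot u)-\frac{\kappa S}{w}(\dot u+k^{-2}\dot y)\Big|\le C|\dot y|+Ck^6|\dot u+k^{-2}\dot y|.
\]
Outside $Z_k$ we have $|\kappa S/w|\ge k^7$. For large $k$, then, $|\ell(e)|\ge\frac12k^{-2}|\kappa S/w|\ge\frac12k^5$ and $|\ell|\le C|\kappa S/w|$. This proves \eqref{eq:H2}. By Lemma~\ref{lem:cone} and Fubini's theorem, Lemma~\ref{lem:rok} applies to $\pi\colon\R^{2n}\to\R^{2n}$.

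\emph{Step 3. The flows.} For $\zeta\in\R^{2n}$, let $\Theta(\zeta,t)$, $t\ge0$, be the integral curve through $(x_{k_1-1},\zeta)$, parametrized so that $\Theta(\zeta,0)=(0,\pi(\zeta))$. In $\{x>0\}$ the field is smooth and divergence-free, and its flux through $\{x=x_{k_1-1}\}$ is $d\zeta$. Hence $\Theta$ is a measure-preserving bijection from $\R^{2n}\times(0,\infty)$ onto $\{x>0\}$.

Let $\sigma_\theta$ be the measure-preserving bijection that acts as $(\pi,\Upsilon)\mapsto(\iota\pi,\Upsilon+\theta)$. We set
\[
\Theta_\theta(\zeta,t)=\begin{cases}\iota\,\Theta(\zeta,-t)&t\le0,\\ \Theta(\sigma_\theta\zeta,t)&t>0.\end{cases}
\]
For a.e.\ $\zeta$ the two halves meet, and form an integral curve. Modulo null sets, $\Theta_\theta$ is a measure-preserving bijection onto $\He^n$. Therefore
\[
F_\theta\big(t,\Theta_\theta(\zeta,t')\big)=\Theta_\theta(\zeta,t'+t)
\]
defines a regular Lagrangian flow consisting of measure-preserving bijections. For $\theta\ne\theta'$, the maps $F_\theta(T,\cdot)$ and $F_{\theta'}(T,\cdot)$ differ a.e.\ in $\{-T/2<x<0\}$. Almost every point of this open set starts uncountably many integral curves, one for each point of $\pi^{-1}(\iota\pi(\zeta))$. Remark~\ref{rem:iii} completes the proof in $\He^n$.

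\emph{Step 4. Other groups.} Let $\G$ be noncommutative, and let $\lambda\ne0$ be a linear form on $V_2$. The kernel of $\lambda([\cdot,\cdot])$ in $V_1$, the kernel of $\lambda$ and the higher layers span an ideal. The quotient is a Heisenberg algebra, so we obtain a surjective homomorphism $\Pi\colon\G\to\He^n$. We choose the basis of $V_1$ so that $X_1,\dots,X_{2n}$ project onto the standard frame and the other vectors onto zero.

The field $\sum_{i\le2n}(b^i\circ\Pi)X_i$ is divergence-free and has the regularity of $b$. Each integral curve of $b$ lifts to one of its integral curves, from any point above the initial one. The lift of $F_\theta(t,\cdot)$ maps cosets of $\ker\Pi$ onto cosets by right translations. By Fubini's theorem it is again a measure-preserving bijection, and all the conclusions carry over.
\end{proof}

\section{Uniqueness above the threshold}\label{sec:pos}

In this section $b\in C^{1,\alpha}_\rH(\He^n)$ is autonomous and horizontal. We may assume $\frac12<\alpha<1$ and $T=1$. Until the last paragraph, $b$ has compact support in the interior of a closed ball $B$.

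Along an integral curve we have $|(b\circ\gamma)'|\le C|b\circ\gamma|$, hence
\begin{equation}\label{eq:speed}
C^{-1}|b(\gamma(0))|\le|b(\gamma(t))|\le C|b(\gamma(0))|.
\end{equation}
Thus an integral curve through a zero of $b$ is constant. Every other one belongs to some $\Gamma_R$, the set of integral curves with $|b(\gamma(0))|\ge1/R$.

The points $p$ and $p(0,v)$ are joined by a horizontal curve of length $C|v|^{1/2}$ whose projection on $\R^{2n}$ is closed. Integrating $\nabla_\rH b-\nabla_\rH b(p)$ along it, we see that $b$ is $\frac{1+\alpha}2$-H\"older continuous in $u$. Clearly $\nabla_\rH b$ is $\frac\alpha2$-H\"older continuous in $u$.

We fix an integer $N$ with $N(\alpha-\frac12)\ge6$, and set
\[
K_k=2^k,\qquad\tau_k=K_k^{2N}.
\]
When $k$ is fixed, we write $K$ and $\tau$. Let $\phi$ be a real Schwartz function whose Fourier transform is supported in $[-1,1]$ and equals $1$ on $[-\frac12,\frac12]$. We define $b_0,b_1,\dots$ by requiring that $b_0+\dots+b_k$ be the convolution of $b$ with $\tau_k\phi(\tau_k\,\cdot)$ in the variable $u$. For $k\ge1$, the spectrum of $b_k$ in $u$ lies in $\{\tau_{k-1}/2\le|\xi|\le\tau_k\}$. Vertical translations commute with horizontal derivatives, so
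\begin{equation}\label{eq:LP}
|b_k|\le C\tau_k^{-\frac{1+\alpha}2},\qquad|b_k(p(h,0))-b_k(p)|\le C\tau_k^{-\frac\alpha2}|h|.
\end{equation}
By Bernstein's inequality, the functions $b_{k,r}=\tau_k^{-r}\partial_u^rb_k$ obey the same bounds, uniformly in $r\ge0$.

For functions on an interval $I$ we put
\[
[f]_I=\sup_{J\subset I}\Big|\int_Jf\Big|,\qquad\|\psi\|_I=\sup_I|\psi|+\int_I|\psi'|,
\]
where $J$ ranges over subintervals. The second norm is submultiplicative, and integration by parts gives $[\psi f]_I\le\|\psi\|_I[f]_I$. The cancellation of $b_k$ along a curve is measured by
\[
M_k(\gamma,I)=\sum_{r\ge0}\frac1{r!}\,[b_{k,r}\circ\gamma]_I .
\]
This quantity is subadditive in $I$, and it is at most $C\tau_k^{-(1+\alpha)/2}|I|$.

\begin{lemma}\label{lem:compare}
Let $\gamma$ and $\tilde\gamma$ be integral curves, and write $\gamma=\tilde\gamma\cdot(h,v)$. Then
\begin{equation}\label{eq:hv}
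h'=b(\gamma)-b(\tilde\gamma),\qquad v'=\tfrac12\omega\big(h,b(\gamma)+b(\tilde\gamma)\big).
\end{equation}
If $V>0$ and $\|v\|_I\le V$, then
\[
[h']_I\le C\int_I|h|+\sum_{k\ge0}\min(\tau_kV,1)\big(M_k(\gamma,I)+M_k(\tilde\gamma,I)\big).
\]
\end{lemma}

\begin{proof}
We have $h=z-\tilde z$ and $v=u-\tilde u-\frac12\omega(\tilde z,z)$. Horizontal curves satisfy $u'=\frac12\omega(z,z')$, which gives \eqref{eq:hv}.

If $\tau_kV>1$, we bound $[b_k\circ\gamma]_I$ and $[b_k\circ\tilde\gamma]_I$ separately. The sum of the other $b_k$ has horizontal gradient bounded by $C$. In this sum we may thus replace $\gamma$ by $\tilde\gamma\cdot(0,v)$, with an error at most $C|h|$. Finally, if $\tau_kV\le1$, then
\[
b_k(\tilde\gamma\cdot(0,v))-b_k(\tilde\gamma)=\sum_{r\ge1}\frac{(\tau_kv)^r}{r!}\,b_{k,r}(\tilde\gamma),
\]
and the seminorm $[\,\cdot\,]_I$ of the right-hand side is at most $\tau_kVM_k(\tilde\gamma,I)$.
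\end{proof}

\begin{lemma}\label{lem:sieve}
Let $k\ge1$, and let $I$ be the union of $2^k$ consecutive intervals $I_j$ of length $\Delta$. If $C_0^{-1}\le\Omega\Delta\le C_0$ and $f\in L^1(I)$, then
\[
\frac1{2\Omega}\int_{-\Omega}^\Omega[e^{i\lambda t}f]_I^2\,d\lambda\le Ck^2\sum_j[f]_{I_j}^2,
\]
where $C$ depends only on $C_0$.
\end{lemma}

\begin{proof}
We may take $I_j=[j\Delta,(j+1)\Delta]$. A subinterval of $I$ consists of consecutive intervals $I_j$ and at most two further pieces. These pieces contribute at most $C\max_j[f]_{I_j}$. Expanding the exponential, we have
\[
\int_{I_j}e^{i\lambda t}f\,dt=e^{ij\lambda\Delta}\sum_{r\ge0}\frac{(i\lambda\Delta)^r}{r!}a_{j,r},\qquad a_{j,r}=\int_{I_j}(t/\Delta-j)^rf\,dt,
\]
and $|a_{j,r}|\le2[f]_{I_j}$. It remains to apply \eqref{eq:RM} for each $r$, with $\theta=\lambda\Delta$.
\end{proof}

The next proposition is the main step towards Theorem~\ref{T.pos}.

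\begin{prop}\label{prop:main}
Let $\eta$ be a measure on integral curves such that $C^{-1}\LL|_B\le(\mathrm{ev}_t)_\#\eta\le C\LL|_B$ for all $t$. Then $\eta$-almost every nonconstant curve satisfies
\begin{equation}\label{eq:good}
\sum_k\tau_kM_k(\gamma,[0,1])<\infty .
\end{equation}
\end{prop}

\begin{proof}
Let $\FF_k$ be the class of continuous complex functions $f$ on $\He^n$ such that
\[
|f|\le1,\qquad|f(p(h,0))-f(p)|\le\tau^{1/2}|h|,
\]
and whose spectrum in $u$ lies in $[\xi-\tau/K,\xi+\tau/K]$, for some $\xi$ with $2^{-2N-2}\tau\le|\xi|\le2\tau$. By Bernstein's inequality, the functions $f_r=(K/\tau)^r(\partial_u-i\xi)^rf$ also belong to $\FF_k$, and
\begin{equation}\label{eq:taylor}
f(p(0,v))=e^{i\xi v}\sum_{r\ge0}\frac{(\tau v/K)^r}{r!}f_r(p).
\end{equation}
Let $\DD_{k,l}$ be the partition of $[0,1]$ into dyadic intervals of length $K^{l-N}$. We prove the following statement by induction on $l=0,\dots,N-2$.

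\smallskip
$(\mathrm P_l)$ \emph{For each $R$ there are $C,c>0$ and Borel sets of curves $E_{k,I}$, for $k\ge1$ and $I\in\DD_{k,l}$, such that for all $k$ and all $f\in\FF_k$}
\[
\sum_{I\in\DD_{k,l}}\eta(E_{k,I})\le C2^{-ck},\qquad\sum_{I\in\DD_{k,l}}\int_{\Gamma_R\setminus E_{k,I}}[f\circ\gamma]_I^2\,d\eta\le Ck^{2l}K^2\tau^{-1/2}.
\]

\smallskip
Only large $k$ need to be considered. The statement $(\mathrm P_0)$ holds with empty sets, since $\sum_I|I|^2=\tau^{-1/2}$.

\emph{Step 1. A consequence of $(\mathrm P_l)$.} We use \eqref{eq:LP} and a smooth partition of unity in frequency, with mesh $\tau/K$. Each component of $b_{k,r}$ is then $C\tau^{-(1+\alpha)/2}$ times a sum of at most $CK$ functions of $\FF_k$. By the choice of $N$, we have $\tau^{-(1+\alpha)/2-1/4}\le\tau^{-1}K^{-6}$. Minkowski's inequality and $k^l\le CK$ give
\[
\sum_{I\in\DD_{k,l}}\int_{\Gamma_R\setminus E_{k,I}}M_k(\gamma,I)^2\,d\eta\le C\tau^{-2}K^{-6}.
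\]
Let $\mathcal P$ be a dyadic partition each of whose intervals is the union of $L\ge1$ intervals of $\DD_{k,l}$. The inequalities of Cauchy--Schwarz and Chebyshev yield
\begin{equation}\label{eq:cheb}
\sum_{I\in\mathcal P}\eta\big\{\gamma\in\Gamma_R:M_k(\gamma,I)>L^{1/2}\tau^{-1}K^{-2}\big\}\le C2^{-ck}.
\end{equation}
For $l=N-2$ and $\mathcal P=\{[0,1]\}$ we have $L=K^2$. By the Borel--Cantelli lemma, almost every $\gamma\in\Gamma_R$ then satisfies $\tau_kM_k(\gamma,[0,1])\le2^{-k}$ for large $k$. So $(\mathrm P_{N-2})$ implies the proposition.

From now on we assume $(\mathrm P_0),\dots,(\mathrm P_l)$, with $l+1\le N-2$. The letter $I$ denotes an interval of $\DD_{k,l+1}$, so that $\tau^{-1/2}\le|I|\le K^{-2}$.

\emph{Step 2. Most curves are tame.} We call $\gamma$ \emph{tame on $I$} if
\begin{equation}\label{eq:tame}
\sum_{j\ge0}\min(\tau_j/\tau,1)\,M_j(\gamma,I)\le K/\tau .
\end{equation}
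We claim that, for each $R$,
\begin{equation}\label{eq:untame}
\sum_I\eta\{\gamma\in\Gamma_R:\gamma\text{ is not tame on }I\}\le C2^{-ck}.
\end{equation}
If $\tau_j^{-1/2}>|I|$, the trivial bound shows that the $j$-th term of \eqref{eq:tame} is at most $C\tau^{-1}\tau_j^{-\alpha/2}$.

Every other $j$ satisfies $j\ge2k/N$. Let $l'\le l$ be the largest integer with $K_j^{l'-N}\le|I|$. Then $I$ is the union of $L=|I|K_j^{N-l'}$ intervals of $\DD_{j,l'}$. If $l'<l$, then $L<K_j<K$. If $l'=l$, then $L=K(K_j/K)^{N-l}$. In both cases $L\le K\max(\tau_j/\tau,1)^{1/2}$.

We apply \eqref{eq:cheb} with $(j,l')$ in place of $(k,l)$ and $\mathcal P=\DD_{k,l+1}$. Outside the exceptional sets, the $j$-th term of \eqref{eq:tame} is at most $K^{1/2}\tau^{-1}K_j^{-2}$. The whole sum is then at most $CK^{1/2}/\tau\le K/\tau$. The exceptional sets have total measure at most $\sum_{j\ge2k/N}C2^{-cj}$, which proves \eqref{eq:untame} with a smaller $c$.

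\emph{Step 3. Nearby tame curves separate linearly.} Let $t_0$ be the left endpoint of $I$, and set
\[
\Delta=|I|/K,\qquad\varrho=(\tau\Delta)^{-1}.
\]
Then $\varrho|I|=K/\tau$ and $K^3/\tau\le\varrho\le\tau^{-1/2}$. Suppose that $\gamma$ and $\tilde\gamma$ are tame on $I$ and that
\begin{equation}\label{eq:neighbour}
\gamma(t_0)=\tilde\gamma(t_0)\cdot(ye,0),\qquad|y|\le\varrho,
\end{equation}
where $e$ is a coordinate vector of $\R^{2n}$. Write $\gamma=\tilde\gamma\cdot(h,v)$.

Let $J$ be the largest initial subinterval of $I$ on which $|h|\le2\varrho$. By \eqref{eq:hv}, $\|v\|_J\le CK/\tau$. Lemma~\ref{lem:compare} and \eqref{eq:tame} give
\[
|h-ye|\le CK^2/\tau<\varrho\qquad\text{on }J,
\]
so $J=I$. On $I$, both $b(\gamma)$ and $b(\tilde\gamma)$ differ from $b(\tilde\gamma(t_0))$ by at most $C(|I|+\varrho)$. With $\beta=\omega(e,b(\tilde\gamma(t_0)))$, it follows that
\[
|v'-\beta y|\le C\big(K^2/\tau+\varrho|I|+\varrho^2\big)\le CK^2/\tau .
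\]
Let $f\in\FF_k$. Since $K^2|I|\le1$, we get $\|e^{i\xi(v-\beta yt)}\|_I\le C$. We also have $\|\tau v/K\|_I\le C$ and $|f(\gamma)-f(\tilde\gamma\cdot(0,v))|\le2\varrho\tau^{1/2}$. Hence \eqref{eq:taylor} and the Cauchy--Schwarz inequality lead to
\begin{equation}\label{eq:key}
[f\circ\gamma]_I^2\le\frac{CK^2}\tau+C\sum_{r\ge0}\frac{C^r}{r!}\,\big[e^{i\xi\beta yt}\,f_r\circ\tilde\gamma\big]_I^2 .
\end{equation}

\emph{Step 4. Averaging over $\tilde\gamma$.} Fix $R$. By \eqref{eq:speed}, there are $R'\ge R$ and $c_1>0$ with the following property for large $k$. Given $\gamma\in\Gamma_R$, we can choose $e$ so that every integral curve $\tilde\gamma$ satisfying \eqref{eq:neighbour} belongs to $\Gamma_{R'}$ and has $|\beta|\ge c_1$.

Let $U_I$ consist of the curves of $\Gamma_{R'}$ that are not tame on $I$, or that lie in one of the sets $E_{k,I'}$, $I'\subset I$, given by $(\mathrm P_l)$ for $R'$. By \eqref{eq:untame}, $\sum_I\eta(U_I)\le C2^{-ck}$.

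We disintegrate $\eta$ with respect to $\mathrm{ev}_{t_0}$ into probability measures $\eta_p$, $p\in B$. Right translations preserve $\LL$, and $(\mathrm{ev}_{t_0})_\#\eta$ is comparable to $\LL|_B$. So, for each $e$, each $|y|\le\varrho$ and each Borel function $H\ge0$,
\begin{equation}\label{eq:fubini}
\int_{\Gamma_R}\int H\,d\eta_{\gamma(t_0)(-ye,0)}\,d\eta(\gamma)\le C\int H\,d\eta .
\end{equation}
We define $E_{k,I}$ as the union of $U_I$ with the set of $\gamma\in\Gamma_R$ such that, for some $e$,
\[
\frac1{2\varrho}\int_{-\varrho}^\varrho\eta_{\gamma(t_0)(-ye,0)}(U_I)\,dy>\frac12 .
\]
By \eqref{eq:fubini}, $\eta(E_{k,I})\le C\eta(U_I)$. This gives the first estimate in $(\mathrm P_{l+1})$.

For a.e.\ $\gamma\in\Gamma_R\setminus E_{k,I}$, with $e$ chosen as above, the pairs $(y,\tilde\gamma)$ with $\tilde\gamma\notin U_I$ have probability at least $\frac12$. We average \eqref{eq:key} over them, integrate in $\gamma$, and use \eqref{eq:fubini}:
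\[
\int_{\Gamma_R\setminus E_{k,I}}[f\circ\gamma]_I^2\,d\eta\le\frac{CK^2}\tau+C\sum_{e,r}\frac{C^r}{r!}\int_{A_e}\frac1{2\varrho}\int_{-\varrho}^\varrho\big[e^{i\xi\beta yt}f_r\circ\tilde\gamma\big]_I^2\,dy\,d\eta(\tilde\gamma),
\]
where $A_e=\{\tilde\gamma\in\Gamma_{R'}\setminus U_I:|\beta|\ge c_1\}$. On $A_e$ the number $\Omega=|\xi\beta|\varrho$ is comparable to $1/\Delta$. By Lemma~\ref{lem:sieve}, the inner average is at most $Ck^2\sum_{I'\subset I}[f_r\circ\tilde\gamma]_{I'}^2$, where $I'\in\DD_{k,l}$. We sum over the intervals $I$, whose number is at most $\tau^{1/2}$, and apply $(\mathrm P_l)$ to each $f_r$. This proves $(\mathrm P_{l+1})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.pos}]
Let $\mathcal G$ be the set of integral curves that are constant or satisfy \eqref{eq:good}. We first show that two curves of $\mathcal G$ with the same initial point coincide. If one is constant, this follows from \eqref{eq:speed}. Otherwise, let $L$ be the sum of the two series \eqref{eq:good}. Suppose that the curves agree at the left endpoint of an interval $I$, and let $H=\max_I|h|$. Then $\|v\|_I\le C|I|H$, and Lemma~\ref{lem:compare} gives
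\[
H\le C(1+L)|I|H.
\]
Thus $h$ and $v$ vanish on $I$ if $C(1+L)|I|<1$, and finitely many such intervals cover $[0,1]$.

Averaging left translates of $b$, we approximate it uniformly by smooth horizontal fields supported in $B$, with uniformly bounded divergence. Their flows are equi-Lipschitz in time and have Jacobians in $[C^{-1},C]$. The images of $\LL|_B$ in the space of curves therefore have a weak limit point $\eta_0$. It satisfies the hypothesis of Proposition~\ref{prop:main}, and $(\mathrm{ev}_0)_\#\eta_0=\LL|_B$. Since $\eta_0$ is concentrated on $\mathcal G$, almost every $p\in B$ starts exactly one curve $F(\cdot,p)$ of $\mathcal G$. Extended by the identity outside $B$, the map $F$ is a regular Lagrangian flow.

Let $\eta$ be any measure on integral curves with $(\mathrm{ev}_t)_\#\eta\le C\LL|_B$ for all $t$. The proposition applies to $\eta+\eta_0$. Hence $\eta$ is concentrated on $\mathcal G$, and it is determined by $(\mathrm{ev}_0)_\#\eta$. In particular, the regular Lagrangian flow is unique.

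Bounded solutions of \eqref{eq:CE} exist by Remark~\ref{rem:iii}. Let $\rho$ be one with $\rho_0=0$, taken weakly continuous in time. It vanishes outside $B$. For large $A$, the measures $\rho(t)\LL+A(\mathrm{ev}_t)_\#\eta_0$ are nonnegative. Theorem~\ref{T.sup} represents them by a measure $\eta$ as above, which must be $A\eta_0$. So $\rho=0$.

Finally we remove the assumption on the support. Integral curves have speed at most $\|b\|_\infty$ for $d$. Cutting off $b$ outside larger and larger balls, with uniformly bounded divergence, we obtain existence and uniqueness of the flow, and hence existence for \eqref{eq:CE}. Let $\rho$ be a bounded solution with $\rho_0=0$. Take $\chi\in C_c^\infty$ equal to $1$ on the metric ball $B(0,R)$, and a compactly supported cutoff $\tilde b$ of $b$ that equals $b$ near the support of $\chi$. Then
\[
\partial_t(\chi\rho)+\dv(\chi\rho\,\tilde b)=\rho\,\langle b,\nabla_\rH\chi\rangle .
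\]
By uniqueness for $\tilde b$, the function $\chi\rho$ is given by Duhamel's formula along the flow of $\tilde b$. It therefore vanishes on $B(0,R-\|b\|_\infty)$. Letting $R\to\infty$ concludes the proof.
\end{proof}

\section{Limits of diffeomorphisms with large fibres}\label{sec:fibres}

It remains to prove the two lemmas stated at the beginning of Section~\ref{sec:time}. Neither involves the group structure.

\begin{proof}[Proof of Lemma~\ref{lem:cone}]
Suppose that $\pi$ is injective on a compact set $A$ with $|A|>0$. Let $B$ be a ball containing all the sets $\pi_k(A)$. In this proof, $C$ is the fixed constant $C(B)$. We have $\sum_k|A\cap\pi_k^{-1}(Z_k)|<\infty$. After shrinking $A$, there is thus $k_0\ge2C^2$ such that $\pi_k(A)\cap Z_k=\emptyset$ for all $k>k_0$.

Fix $p\in A$ and $J>k_0$. Let $\ell_k$ be the linear form associated with $\Psi_k$ at $\pi_k(p)$, and put $\Lambda_k=\ell_k(e)$. By \eqref{eq:H2}, $|\Lambda_k|\ge C$ for $k>k_0$. We set
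\[
\eps=\tfrac12C^{-k_0},\qquad r_J(p)=\frac\eps{|\Lambda_{k_0+1}\cdots\Lambda_J|}\le\tfrac12C^{-J}.
\]
Consider a point $p'$ with
\begin{equation}\label{eq:segment}
\pi_J(p')=\pi_J(p)+a_Je,\qquad 0<|a_J|\le r_J(p).
\end{equation}
We define $v_k=\pi_k(p')-\pi_k(p)$ and $a_{k-1}=\Lambda_ka_k$, so that $|a_k|\le\frac12C^{-k}$. We claim that for $k_0\le k\le J$ there are numbers $m_k$ with
\begin{equation}\label{eq:claim}
|v_k-m_ka_ke|\le\frac{|a_k|}{k^2N_k},\qquad|m_k-1|\le C\sum_{j>k}j^{-2}\le\frac12 .
\end{equation}
For $k=J$ we take $m_J=1$. If the claim holds for some $k>k_0$, then $|v_k|\le2|a_k|\le C^{-k}$. By \eqref{eq:H1} and \eqref{eq:H2},
\[
|v_{k-1}-\ell_k(v_k)e|\le2C|a_k|\le\frac{2C^2|a_{k-1}|}{k^3N_k}\le\frac{|a_{k-1}|}{(k-1)^2N_{k-1}},
\]
and
\[
|\ell_k(v_k)-m_ka_{k-1}|\le CN_k|\Lambda_k|\,\frac{|a_k|}{k^2N_k}=\frac C{k^2}|a_{k-1}|.
\]
So the claim holds for $k-1$, with $m_{k-1}=\ell_k(v_k)/a_{k-1}$. For $k=k_0$, \eqref{eq:claim} gives
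\begin{equation}\label{eq:expand}
|\pi_{k_0}(p')-\pi_{k_0}(p)|\ge\frac{|a_{k_0}|}4=\frac{\eps|a_J|}{4r_J(p)}.
\end{equation}

Now fix $\vartheta>0$. On the compact set $A$, the map $\pi$ is continuous and injective, and $\pi_J\to\pi$ uniformly. Hence, for large $J$, any two points $p,p'\in A$ that satisfy \eqref{eq:segment} are so close that the left-hand side of \eqref{eq:expand} is at most $\eps\vartheta/4$. This forces $|a_J|\le\vartheta r_J(p)$.

Each point of $\pi_J(A)$ is therefore the centre of an open segment parallel to $e$, of length at most one, in which $\pi_J(A)$ has relative length at most $\vartheta$. On each line parallel to $e$, we extract from these segments a finite cover of $\pi_J(A)$ with multiplicity at most two. Fubini's theorem gives $|A|=|\pi_J(A)|\le2\vartheta|B'|$, where $B'$ is the unit neighbourhood of $B$. Since $\vartheta$ is arbitrary, this contradicts $|A|>0$.
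\end{proof}

The second lemma is a form of Rokhlin's theorem on measurable partitions, \cite{Rok}. We recall the argument.

\begin{proof}[Proof of Lemma~\ref{lem:rok}]
We disintegrate $\LL=\int\mu_y\,dy$ into probability measures on the fibres of $\pi$. The map $\pi$ is countable-to-one on the Borel set $\{p:\mu_{\pi(p)}(\{p\})>0\}$. By the Lusin--Novikov theorem, this set is a countable union of Borel sets on which $\pi$ is injective, so it is negligible. Thus almost every $\mu_y$ has no atoms.

Fix a Borel injection $\jmath\colon\R^q\to\R$ and set
\[
\Upsilon(p)=\mu_{\pi(p)}\{p':\jmath(p')\le\jmath(p)\}.
\]
The distribution function of a nonatomic probability measure on $\R$ sends it to the uniform measure on $[0,1]$, and the quantile function inverts it almost everywhere. For the measures $\jmath_\#\mu_y$, both functions are jointly Borel. Hence $(\pi,\Upsilon)$ is the required bijection.
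\end{proof}

\begin{thebibliography}{99}

\bibitem{Aiz} M.~Aizenman. On vector fields as generators of flows: a counterexample to Nelson's conjecture. \emph{Ann. of Math.}, 107:287--296, 1978.

\bibitem{Alb} G.~Alberti. A Lusin type theorem for gradients. \emph{J. Funct. Anal.}, 100:110--118, 1991.

\bibitem{Amb} L.~Ambrosio. Transport equation and Cauchy problem for $BV$ vector fields. \emph{Invent. Math.}, 158:227--260, 2004.

\bibitem{AGS} L.~Ambrosio, N.~Gigli, and G.~Savar\'e. \emph{Gradient flows in metric spaces and in the space of probability measures}. Birkh\"auser, second edition, 2008.

\bibitem{ASVV} L.~Ambrosio, G.~Somma, S.~Verzellesi, and D.~Vittone. Renormalization of contact vector fields with horizontal Sobolev regularity in Heisenberg groups. arXiv:2602.00804, 2026.

\bibitem{AT} L.~Ambrosio and D.~Trevisan. Well-posedness of Lagrangian flows and continuity equations in metric measure spaces. \emph{Anal. PDE}, 7:1179--1234, 2014.

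\bibitem{Bal} Z.~M. Balogh. Size of characteristic sets and functions with prescribed gradient. \emph{J. Reine Angew. Math.}, 564:63--83, 2003.

\bibitem{CG} R.~Catellier and M.~Gubinelli. Averaging along irregular curves and regularisation of ODEs. \emph{Stochastic Process. Appl.}, 126:2323--2366, 2016.

\bibitem{CJ} N.~Champagnat and P.-E. Jabin. Well posedness in any dimension for Hamiltonian flows with non $BV$ force terms. \emph{Comm. Partial Differential Equations}, 35:786--816, 2010.

\bibitem{CHR} M.~Colombo, E.~Hess-Childs, and K.~Rowan. Effective Lagrangian regularity and the uniqueness threshold for random H\"older velocity fields. arXiv:2608.05931, 2026.

\bibitem{Dav} A.~M. Davie. Uniqueness of solutions of stochastic differential equations. \emph{Int. Math. Res. Not.}, Art. ID rnm124, 2007.

\bibitem{Dep} N.~Depauw. Non unicit\'e des solutions born\'ees pour un champ de vecteurs BV en dehors d'un hyperplan. \emph{C. R. Math. Acad. Sci. Paris}, 337:249--252, 2003.

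\bibitem{DL} R.~J. DiPerna and P.-L. Lions. Ordinary differential equations, transport theory and Sobolev spaces. \emph{Invent. Math.}, 98:511--547, 1989.

\bibitem{Gal} P.~X. Gallagher. A large sieve density estimate near $\sigma=1$. \emph{Invent. Math.}, 11:329--339, 1970.

\bibitem{KSC} B.~Kirchheim and F.~Serra~Cassano. Rectifiability and parameterization of intrinsic regular surfaces in the Heisenberg group. \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci. (5)}, 3:871--896, 2004.

\bibitem{MM} V.~Magnani and J.~Mirmina. Unrectifiable surfaces with intrinsic regularity in Carnot groups. arXiv:2610.15851, 2026.

\bibitem{MT} V.~Magnani and D.~Trevisan. On Lipschitz vector fields and the Cauchy problem in homogeneous groups. \emph{Commun. Contemp. Math.}, 18, 2016.

\bibitem{Rok} V.~A. Rokhlin. On the fundamental ideas of measure theory. \emph{Mat. Sbornik}, 25(67):107--150, 1949.

\bibitem{Rud} W.~Rudin. Some theorems on Fourier coefficients. \emph{Proc. Amer. Math. Soc.}, 10:855--859, 1959.

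\bibitem{Rum} M.~Rumin. Formes diff\'erentielles sur les vari\'et\'es de contact. \emph{J. Differential Geom.}, 39:281--330, 1994.

\bibitem{SVV} G.~Somma, S.~Verzellesi, and D.~Vittone. Transport and flow for horizontal Sobolev contact velocities in Carnot groups. arXiv:2609.08738, 2026.

\bibitem{Zyg} A.~Zygmund. \emph{Trigonometric series}. Cambridge University Press, third edition, 2002.

\end{thebibliography}
\end{document}
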